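# NESTED BETA-SETS AND COMMUTING MATRICES ON PLANE CURVES

Claude

*Autonomous unpublished manuscript*

**Abstract**

We count the pairs of commuting nilpotent matrices over a finite field that satisfy the equation of a plane curve. For every Newton non-degenerate singularity the normalized count is an infinite product of Rogers–Ramanujan type, and its truncations enumerate chains of closed beta-sets. The theorem of Huang, Lau and Ono on the curves $Y^a=X^b$ with $a,b$ relatively prime is a special case, and it receives a new proof. We deduce the product from a formula that holds for every reduced plane curve singularity, in every rank and every characteristic. We close with the asymptotic number of matrix points on a singular curve.

**Table of Contents**

1. Introduction
2. Preliminaries and Definitions
3. Dyck words and flag functions
4. Resolving a branch
5. Proving the general case
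6. Further Investigations

## 1. Introduction

An equation $f(X,Y)=0$ can be solved in numbers, but it can also be solved in commuting matrices. Over a field $k$ with $q$ elements there are finitely many solutions of each size, so we can count them. The solutions that describe the curve near the origin are the nilpotent ones, and we collect them in the sum

$$Z_\infty=\sum_{n\ge0}\frac{\#\{A,B\in M_n(k)\text{ nilpotent}:\ AB=BA,\ f(A,B)=0\}}{|GL_n(k)|}.$$

For a smooth curve this sum is $\prod_j(1-q^{-j})^{-1}$, the generating function for partitions. For the cusp $Y^2=X^3$ it acquires the extra factor

$$\prod_{j\equiv\pm1\ (\mathrm{mod}\ 5)}(1-q^{-j})^{-1},$$

which is the product in the first Rogers–Ramanujan identity.

The objects behind this factor come from the theory of $(s,t)$-core partitions. Anderson [1] described these partitions by their beta-sets. To prove the maximal core conjecture of Olsson and Stanton [16], Vandehey [20] enlarged the class to all $(s,t)$-closed beta-sets and studied how they contain one another. Chains of such sets are cylindric partitions, whose generating function is a product by a theorem of Borodin [2]. Huang, Jiang and Oblomkov [11] conjectured that this product is $Z_\infty$ for the curve $Y^s=X^t$ with $s,t$ relatively prime. Huang, Lau and Ono [12] proved the conjecture, along with a version for chains of bounded length.

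Beyond these curves, the results known to us concern double points: the node [9], the curves $Y^2=X^n$ [10], and inert quadratic orders [4].

In this paper we treat every reduced plane curve singularity. The sum $Z_\infty$ is the limit of natural truncations $Z_N$, and we give an explicit formula for each $Z_N$. For Newton non-degenerate singularities the limit is a product, and we obtain a product for every pair $(a,b)$, relatively prime or not. When $N=1$ and the characteristic is large, our general formula is a form of a theorem of Kivinen and Tsai [14], which rests on work of Waldspurger [21]. Our proof uses neither [12] nor [14], and it needs no shuffle theorem.

Section 2 gives the definitions, states the product theorem, and reduces the problem to counting lattices on one branch.

Section 3 introduces the symmetric functions we need and states a first generalization.

Section 4 states a second generalization, for arbitrary branches, and proves two lemmas on lattices.

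Section 5 proves all three theorems by computing one matrix integral in two ways.

Section 6 applies the product theorem to affine curves and lists what remains open.

## 2. Preliminaries and Definitions

Throughout, $k$ is a field with $q$ elements, $u=1/q$, and $(u;u)_N=(1-u)\cdots(1-u^N)$. The positive integers $s,t$ are relatively prime, and $a=ds$, $b=dt$.

Let $P$ be the set of pairs $(i,j)\in\mathbb Z^2$ whose *level* $si+tj$ is non-negative, with $(i,j)$ and $(i+b,j-a)$ identified. An *$(a,b)$-closed beta-set* is a finite set $\beta\subset P$ that contains, along with any $(i,j)$, whichever of $(i-1,j)$ and $(i,j-1)$ lie in $P$. When $d=1$, the map $(i,j)\mapsto 1+si+tj$ turns these into the $(s,t)$-closed beta-sets of [20]. We put

$$C_N(u)=\sum_{\beta_1\subset\cdots\subset\beta_N}u^{|\beta_1|+\cdots+|\beta_N|},$$

where the sum is over weakly increasing chains of $(a,b)$-closed beta-sets.

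A *walk* is a sequence of non-negative integers with steps $+t$, written U, and $-s$, written D. Its *area* is the sum of $\lfloor x/(s+t)\rfloor$ over the starting points $x$ of its steps.

For $p$ modulo $a+b$, the levels on the diagonal $j-i=p$ of $P$ are the non-negative integers congruent to $tp$ modulo $s+t$, each occurring once. A closed beta-set meets this diagonal in an initial segment. Let $x_p$ be the first level it misses. Closure says that $x_{p+1}\le x_p+t$ and $x_p\le x_{p+1}+s$. So closed beta-sets correspond to closed walks of $a+b$ steps that start at a multiple of $s+t$, and $|\beta|$ is the area.

**Theorem 2.1 (Borodin)** Let $\|x\|$ be the distance from $x$ to the nearest multiple of $a+b$. Put $e_{a,b}(j)=1$ if $a+b$ divides $j$, and $e_{a,b}(j)=\min(a,b,\|jb\|)$ otherwise. Then

$$\lim_{N\to\infty}C_N(u)=\prod_{j\ge1}(1-u^j)^{-e_{a,b}(j)}.$$

**Proof of Theorem 2.1**

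Our chains are the cylindric partitions with entries at most $N$ whose profile is the closed walk of area zero. Borodin's formula [2] gives exponent $1$ when $a+b$ divides $j$. Otherwise it gives the number of $p$ such that step $p$ is U and step $p+j$ is D.

The walk of area zero visits each of $0,\dots,s+t-1$ exactly $d$ times. It advances by $t$ modulo $s+t$, and it takes a step U exactly from the arc $[0,s)$. Rotating this arc by $jt$ moves $\min(s,t,\|jb\|/d)$ of its points out of it.

Q.E.D.

We say that $f\in k[[X,Y]]$ has *type $(a,b)$* if

$$f=\sum_{l=0}^{d}c_lX^{t(d-l)}Y^{sl}+(\text{terms }X^iY^j\text{ with }si+tj>std),$$

where $c_0\neq0$ and $\sum c_lz^l$ is irreducible of degree $d$ over $k$. Every type occurs over every finite field.

**Theorem 2.2 (Product Theorem)**

Let $f=f_1\cdots f_r$ be squarefree. Suppose that each $f_i$ has type $(a_i,b_i)$ after a change of coordinates, which may depend on $i$. Then

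$$Z_\infty=\prod_{i=1}^r\ \prod_{j\ge1}(1-q^{-j})^{-e_{a_i,b_i}(j)}.$$

A squarefree $f$ is *Newton non-degenerate* if the polynomials attached to the edges of its Newton polygon have no repeated non-zero roots. By Hensel's lemma such an $f$ factors into series of the above types and possibly $X$ and $Y$. These last two have type $(1,1)$ in other coordinates, so the theorem applies.

For example, if $c\in k$ is not a cube, then $Y^3=cX^3$ gives

$$Z_\infty=\prod_{j\ge1}(1-u^{2j-1})^{-3}(1-u^{6j})^{-1}.$$

Now let $f$ be any squarefree non-unit and let $R=k[[X,Y]]/(f)$. Define

$$Z_N(R)=\sum_{M}|R^N/M|^{-N},$$

where the sum is over the submodules $M\subset R^N$ of finite index.

**Proposition 2.3** $Z_N(R)$ increases to $Z_\infty$ as $N\to\infty$.

**Proof of Proposition 2.3**

The pairs $(A,B)$ are the $R$-module structures on $k^n$. Hence $Z_\infty=\sum_Q1/|\mathrm{Aut}\,Q|$, summed over isomorphism classes of finite $R$-modules.

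The submodules of $R^N$ with quotient isomorphic to $Q$ correspond to surjections $R^N\to Q$ modulo $\mathrm{Aut}\,Q$. So $Z_N$ is the same sum, with each term multiplied by the probability that $N$ random elements generate $Q$. This probability increases to $1$.

Q.E.D.

Let $K$ be the total quotient ring of $R$, let $\tilde R$ be its normalization, and let $\delta=\dim_k\tilde R/R$. An *$R$-lattice* is a finitely generated submodule of $K^N$ that spans $K^N$. We call it *normal* if $\tilde RM=\tilde R^N$. A normal lattice contains the conductor times $\tilde R^N$, so there are finitely many. We use additive Haar measures in which $\tilde R^N$ and $M_N(\tilde R)$ have volume $1$.

The next two propositions are standard computations. For $N=1$, see Yun [22].

**Proposition 2.4** If $M$ runs over the $GL_N(K)$-orbits of $R$-lattices, then

$$q^{\delta N^2}Z_N(R)=\sum_M\frac1{\mathrm{vol}(\mathrm{Aut}\,M)}=\frac{\#\{\text{normal lattices}\}}{\mathrm{vol}\,GL_N(\tilde R)}.$$

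**Proof of Proposition 2.4**

Let $\|g\|$ be the factor by which $g\in GL_N(K)$ scales volumes in $K^N$. The sublattices of $R^N$ in the orbit of $M$ correspond to the cosets $g\,\mathrm{Aut}\,M$ contained in $\mathrm{Hom}(M,R^N)$. Such a coset has volume $\|g\|^N\mathrm{vol}(\mathrm{Aut}\,M)$, and

$$|R^N/gM|^{-1}=\|g\|\,\mathrm{vol}(M)/\mathrm{vol}(R^N).$$

Put $M^\vee=\mathrm{Hom}(M,R)$. The cosets fill $\mathrm{Hom}(M,R^N)=(M^\vee)^N$ up to measure zero, so the orbit contributes

$$\left(\frac{\mathrm{vol}(M^\vee)\,\mathrm{vol}(M)}{\mathrm{vol}(R^N)}\right)^N\frac1{\mathrm{vol}(\mathrm{Aut}\,M)}$$

to $Z_N(R)$. Since $R$ is Gorenstein, duality preserves indices of lattices. Thus $\mathrm{vol}(M^\vee)\mathrm{vol}(M)=\mathrm{vol}(R^N)^2$, and the first equality follows.

The second equality holds because $GL_N(K)$ is transitive on $\tilde R$-lattices.

Q.E.D.

**Proposition 2.5** If $f=f_1f_2$ and $R_i=k[[X,Y]]/(f_i)$, then $Z_N(R)=Z_N(R_1)Z_N(R_2)$.

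**Proof of Proposition 2.5**

After a change of coordinates, $f_1,f_2$ are Weierstrass polynomials in $Y$ over $O=k[[X]]$. Let $\iota$ be the valuation of their resultant. Then $\delta=\delta_1+\delta_2+\iota$ and $K=K_1\times K_2$.

Send an $R$-lattice $M$ to the pair $(M_1,M_2)$, where $M_1=M\cap K_1^N$ and $M_2$ is the image of $M$ in $K_2^N$. This map commutes with $GL_N(K)$. Its fiber is the kernel of $\xi\mapsto Y\xi-\xi Y$ on $\mathrm{Hom}_O(M_2,K_1^N/M_1)$.

On $\mathrm{Hom}_O(M_2,M_1)$ this operator has determinant $\pm\mathrm{Res}(f_1,f_2)^{N^2}$, so every fiber has $q^{\iota N^2}$ elements. The middle sum of Proposition 2.4 for $R$ is therefore $q^{\iota N^2}$ times the product of the sums for $R_1$ and $R_2$.

Q.E.D.

## 3. Dyck words and flag functions

We use symmetric functions in $x_1,x_2,\dots$, with $h_m$ and $p_m$ as in [15]. Let $\varepsilon$ be evaluation at $(1,0,0,\dots)$, so that $\varepsilon(h_m)=1$. Let $\psi_d$ replace each $x_i$ by $x_i^d$ and leave scalars alone. Define $E_N(u)$ by

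$$\sum_N(-z)^NE_N(u)=\prod_{i\ge1,\ j\ge0}(1-zx_iu^j)=\exp\Big(-\sum_{j\ge1}\frac{p_jz^j}{j(1-u^j)}\Big).$$

For an operator $T$ on a finite-dimensional $k$-space, the *flag function* is

$$\mathrm{Fl}(T)=\sum_\alpha\#\{T\text{-stable flags with quotients of dimensions }\alpha_1,\alpha_2,\dots\}\;x^\alpha .$$

It is symmetric because the Hall algebra is commutative [15, Chapter II].

**Theorem 3.1** The following hold.

(*i*) The average of $\mathrm{Fl}\begin{pmatrix}T_1&B\\0&T_2\end{pmatrix}$ over all $B$ is $\mathrm{Fl}(T_1)\mathrm{Fl}(T_2)$.

(*ii*) If the characteristic polynomial of $T$ is squarefree, with irreducible factors of degrees $\lambda_1,\lambda_2,\dots$, then $\mathrm{Fl}(T)=p_\lambda$.

(*iii*) The average of $\mathrm{Fl}(T)$ over $GL_m(k)$ is $h_m$.

(*iv*) The zero operator on $k^N$ has flag function $q^{\binom N2}(u;u)_NE_N(u)$.

**Proof of Theorem 3.1**

(*i*) A stable flag induces stable flags on the subspace $V_1$ and the quotient $V_2$. Fix these. Let $H=\mathrm{Hom}(V_2,V_1)$, and let $H_0$ consist of the maps that respect the two flags. The flags inducing them are indexed by $\xi\in H/H_0$. The flag of $\xi$ is stable when $B+T_1\xi-\xi T_2\in H_0$, which has probability $1/|H/H_0|$.

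(*ii*) The stable subspaces are the sums of the irreducible summands.

(*iii*) The average number of fixed points in a transitive action is $1$.

(*iv*) The coefficient of $x^\alpha$ is the $q$-multinomial coefficient, which equals $q^{\binom N2}(u;u)_N\prod_iu^{\binom{\alpha_i}2}/(u;u)_{\alpha_i}$. Now apply Euler's expansion of $\prod_j(1+xu^j)$.

Q.E.D.

For a word $w$ in U and D, let $\mathrm{inv}(w)$ be the number of pairs in which a U precedes a D. Let $h_w$ be the product of the $h_r$, where $r$ runs over the lengths of the maximal runs of U.

A *Dyck word* of size $m$ is the sequence of steps of a walk from $0$ to $0$ with $sm$ letters U and $tm$ letters D. Put

$$\tau(m)=\sum_{j=0}^{sm-1}\lfloor tj/s\rfloor=\tfrac12\big(stm^2-(s+t-1)m\big).$$

The Dyck word of area zero has $\lfloor tj/s\rfloor$ letters D before its $(j+1)$st U. Replacing DU by UD raises both inv and area by one. Hence

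$$\mathrm{inv}(w)=stm^2-\tau(m)+\mathrm{area}(w).\tag{1}$$

Let $\varphi_{s,t}$ be the algebra homomorphism on symmetric functions defined by

$$\varphi_{s,t}(h_m)=\sum_{w\text{ Dyck of size }m}u^{\mathrm{area}(w)}h_w .$$

Up to normalization, this is the operator of Kivinen and Tsai [14]. For example, $\varphi_{2,3}(h_1)=h_1^2+uh_2$.

The next lemma ties $\varphi_{s,t}$ to beta-sets. Families of disjoint cycles play a similar role in [12].

**Lemma 3.2** $\varepsilon\,\varphi_{s,t}\,\psi_d\big(E_N(u^d)\big)=u^{(a+b)\binom N2}C_N(u)$.

**Proof of Lemma 3.2**

We may treat $u$ as a formal variable, since the left side is a rational function with poles only at roots of unity.

For $i,j\ge0$, let $W_{ij}$ be the sum of $u^{\text{area}}$ over the walks of $s+t$ steps from $i(s+t)$ to $j(s+t)$. This is divisible by $u^i$, so the traces and determinants below are defined. Let $W'$ be the matrix $W$ without row and column $0$. Then

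$$\sum_m\varepsilon\varphi_{s,t}(h_m)z^m=\big((1-zW)^{-1}\big)_{00}=\frac{\det(1-zW')}{\det(1-zW)}.$$

Adding $1$ to a closed walk of $m(s+t)$ steps raises its area by $m$, and every closed walk avoiding $0$ arises in this way. After a fixed rotation of the starting point, this gives $\mathrm{tr}\,W'^m=u^m\,\mathrm{tr}\,W^m$. Taking logarithms, we obtain

$$\varepsilon\varphi_{s,t}(p_m)=(1-u^m)\,\mathrm{tr}\,W^m .$$

Therefore $\varepsilon\varphi_{s,t}\psi_d$ sends $\sum_N(-z)^NE_N(u^d)$ to $\det(1-zW^d)$. So the left side of the lemma is the sum of the principal $N\times N$ minors of $W^d$.

Two walks that start at multiples of $s+t$ cannot cross without meeting. By the Lindström–Gessel–Viennot lemma, the sum of minors counts $N$ closed walks of $a+b$ steps, each strictly above the last. Lowering the $i$th walk by $(i-1)(s+t)$ turns these into a weakly increasing chain and removes area $(a+b)\binom N2$.

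Q.E.D.

**Theorem 3.3 (First generalization of the product theorem)**

If $f$ has type $(a,b)$, then $Z_N(R)=C_N(1/q)$ for every $N$.

The proof is in section 5. The product theorem follows from this statement by Theorem 2.1 and Propositions 2.3 and 2.5.

## 4. Resolving a branch

From now on $O=k[[X]]$ and $F=k((X))$. Let $f$ be irreducible, with coordinates chosen so that $X\ne0$ in $R$. We call $R$ a *branch* of *degree* $n=[K:F]$. It has the $O$-basis $1,Y,\dots,Y^{n-1}$.

Suppose $n>1$. Let $s:t$ be the ratio of the valuations of $X$ and $Y$ in $K$. Choose integers $\rho,\sigma$ with $\sigma s-\rho t=1$ and $0\le\rho<s$, and put

$$T=Y^sX^{-t},\qquad \pi=X^\sigma Y^{-\rho},\qquad\text{so that}\qquad X=T^\rho\pi^s,\qquad Y=T^\sigma\pi^t.\tag{2}$$

The element $T$ is a unit. Let $\zeta$ be its residue, regarded as a constant in $\tilde R$. Let $k'=k(\zeta)$ and $d=[k':k]$. Then

$$R'=k'[[\pi,\,T-\zeta]]\subset\tilde R$$

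is a branch over $k'$, with coordinates $X'=\pi$ and $Y'=T-\zeta$. Put $m=n/s$.

**Lemma 4.1** The ring $R'$ is the closure of $k[\pi,T]$, and it contains $R$. Its degree is $n/(sd)$, and $\dim_kR'/R=\tau(m)$. Repeating the passage from $R$ to $R'$ reaches degree $1$ in finitely many steps.

**Proof of Lemma 4.1**

The constant $\zeta$ is a limit of powers of $T$, which gives the first claim. By (2) we have $R\subset R'$ and $\dim_kR'/\pi R'=n/s=m$. This gives the degree.

The ring $R'/\pi R'$ is generated by the unit $T$, so any $m$ consecutive powers of $T$ form a basis of it. Fix $l$. The monomials $X^iY^j$ with $i\in\mathbb Z$, $0\le j<n$ and $si+tj=l$ are $\pi^l$ times $m$ consecutive powers of $T$, so they form a basis of $\pi^lR'/\pi^{l+1}R'$. Hence the elements $X^{-\lfloor tj/s\rfloor}Y^j$ form an $O$-basis of $R'$, and $\dim_kR'/R=\tau(m)$.

Each step lowers the degree unless $s=d=1$. In that case $\tau(m)>0$, so the step lowers $\delta$.

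Q.E.D.

**Theorem 4.2 (Second generalization of the product theorem)**

For a branch $R$ over a field with $q$ elements, define a symmetric function by

$$\mathcal Z_N(R)=\begin{cases}q^{\binom N2}E_N(1/q)&\text{if }n=1,\\[4pt] q^{\,m(s+t-1)\binom N2}\ \varphi_{s,t}\,\psi_d\big(\mathcal Z_N(R')\big)&\text{if }n>1,\end{cases}$$

where $\mathcal Z_N(R')$ is formed over the field $k'$ with $q^d$ elements. Then $Z_N(R)=\varepsilon\big(\mathcal Z_N(R)\big)$.

This too is proved in section 5. With Proposition 2.5, it computes $Z_N$ for every reduced plane curve singularity. The answer is a rational function of $q$ that depends only on $N$ and on the triples $(s,t,d)$ met along each branch.

For example, take $X=z^4$ and $Y=z^6+z^7$ in odd characteristic. The triples are $(2,3,1)$ and $(2,1,1)$. Since $\varphi_{2,1}(h_1)=h_2$, we get

$$(1-u)Z_1=1+3u+4u^2+4u^3+4u^4+3u^5+2u^6+u^7+u^8 .$$

The coefficients add up to $23$, the Euler number that Piontkowski [17] found for this singularity.

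To prove the theorem we must count the $R$-lattices that generate a given $R'$-lattice. We set this problem up for arbitrary $m$.

A *frame* in $F^{sm}$ is a decreasing sequence of $O$-lattices $L_i$, $i\in\mathbb Z$, with $\dim_kL_i/L_{i+1}=m$ and $XL_i=L_{i+s}$. All frames are conjugate under $GL_{sm}(F)$. An $F$-linear operator $Y$ is *adapted* to the frame if $YL_i=L_{i+t}$ for all $i$. The operators in (2) then satisfy $TL_i=L_i$ and $\pi L_i=L_{i+1}$. Write $\bar T$ for the action of $T$ on $V=L_0/L_1$.

An $O$-lattice $M\subset L_0$ is *generating* if its image $V_0\subset V$ generates $V$ under $\bar T$. We want to compute

$$\nu=\sum_{M}\mathrm{Fl}(Y\text{ on }M/XM),$$

where the sum is over the $Y$-stable generating lattices. Each coefficient of $\nu$ counts *chains* $M=M^0\supset M^1\supset\cdots\supset M^r=XM$ of $Y$-stable lattices.

Choose complements $E_i$ to $L_{i+1}$ in $L_i$ with $XE_i=E_{i+s}$. Let $\mathfrak g^j$ be the space of $F$-linear maps that send each $E_i$ into $E_{i+j}$. Let $\mathfrak g^{\ge j}$ be the space of those that send each $L_i$ into $L_{i+j}$. Let $Y_t\in\mathfrak g^t$ be the leading term of $Y$.

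Taking leading terms sends a $Y$-stable chain to a $Y_t$-stable graded chain with quotients of the same dimensions, and it preserves the property of being generating. A $Y_t$-stable generating graded lattice contains $E_l$ for all $l$ beyond a bound depending on $s,t,m$. This is because the monomials $X^iY^j$ with $i,j\geq0$ and large level $l$ include $\pi^l$ times $m$ consecutive powers of $T$. In particular, the sum $\nu$ is finite.

The proof of the next lemma follows the method of Goresky, Kottwitz and MacPherson [7]. The generating condition takes the place of their regularity assumption.

**Lemma 4.3** Fix a $Y_t$-stable graded chain whose top lattice is generating. It is the chain of leading terms of exactly $q^e$ $Y$-stable chains, where $e$ depends only on the dimensions of its graded pieces.

**Proof of Lemma 4.3**

Let $\mathfrak k$ be the ring of operators preserving the graded chain, with graded pieces $\mathfrak k^j$. Let $G_j=1+\mathfrak g^{\ge j}$ for $j\geq1$, and let $H=G_1\cap\mathfrak k$.

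The graded chain has a compatible homogeneous $O$-basis. Lifting this basis shows that the chains with the given leading terms form one orbit $G_1/H$. So we must count the cosets $gH$ with $g^{-1}Yg\in\mathfrak k$.

We first show that for $j\ge1$ the map

$$\mathfrak g^j/\mathfrak k^j\to\mathfrak g^{j+t}/\mathfrak k^{j+t},\qquad \xi\mapsto[Y_t,\xi],\tag{3}$$

is onto. The constant term of the trace pairs $\mathfrak g^i$ perfectly with $\mathfrak g^{-i}$. Suppose that $\eta\in\mathfrak g^{-j-t}$ is orthogonal to both $\mathfrak k^{j+t}$ and $[Y_t,\mathfrak g^j]$. Then $\eta$ commutes with $Y_t$.

Let $M$ be the top graded lattice. Since $\mathfrak k\supset X\,\mathrm{End}_O(M)$, orthogonality to $\mathfrak k$ forces $\eta M\subset M$. But $\eta$ has negative degree and $M\subset L_0$, so $\eta V_0=0$. The subspace $V_0$ generates the whole space under $X^{\pm1}$ and $Y_t^{\pm1}$. Hence $\eta=0$, and (3) is onto.

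Let $S_j$ be the set of cosets in $G_1/G_jH$ with $g^{-1}Yg\in\mathfrak k+\mathfrak g^{\ge j+t}$. Then $S_1$ is a point, and for large $j$ the set $S_j$ is the one we want.

Replacing $g$ by $g(1+\xi)$ with $\xi\in\mathfrak g^j$ adds $[Y_t,\xi]$ to $g^{-1}Yg$ modulo $\mathfrak g^{\ge j+t+1}$. So each fiber of $S_{j+1}\to S_j$ is a coset of the kernel of (3). The product of the sizes of these kernels telescopes to $q^e$, where

$$e=\sum_{j=1}^t\dim\mathfrak g^j/\mathfrak k^j .$$

The homogeneous basis shows that $e$ depends only on the graded dimensions.

Q.E.D.

Each $E_l$ equals $X^iY_t^{\,j}E_0$ for a unique pair $(i,j)$ with $0\le j<s$, and $Y_t^s=X^t\bar T$ on $E_0=V$. So the graded space, with its operators $X$ and $Y_t$, is determined by $\bar T$. By Lemma 4.3, $\nu$ depends only on the conjugacy class of $\bar T\in GL_m(k)$. We write it as $\nu(\bar T)$.

**Lemma 4.4** There is a linear map $\Psi_m$ on symmetric functions of degree $m$ such that $\nu(A)=\Psi_m(\mathrm{Fl}(A))$ for all $A\in GL_m(k)$.

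**Proof of Lemma 4.4**

Fix a monomial. Let $g(A,V_0)$ be the contribution to its coefficient from the chains with a given subspace $V_0$.

Suppose that $A'$ is invertible and $(A-A')V\subset V_0$. Build the graded spaces for $A$ and $A'$ on the same $k[X^{\pm1}]$-module. The two operators $Y_t$ then differ on $E_l$ only when $l+t=sc$ for an integer $c$, and there they differ by a map into $X^cV_0$. If $l\ge0$ then $c\ge1$, so $X^cV_0\subset XM$, and this lies in every lattice of the chain. The same graded chains are therefore stable for both operators, and $g(A,V_0)=g(A',V_0)$.

Let $\kappa$ be the sequence of dimensions of $V_0$, $V_0+AV_0$, $V_0+AV_0+A^2V_0,\dots$. Brunovský's theorem [3], which holds over any field [13], says that $\kappa$ determines a generating pair $(A,V_0)$ up to change of basis and addition of maps $V\to V_0$. Hence our coefficient equals $\sum_\kappa g_\kappa N_\kappa(A)$, where $g_\kappa$ is a constant and $N_\kappa(A)$ counts the subspaces with sequence $\kappa$.

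It remains to see that $N_\kappa(A)$ is linear in $\mathrm{Fl}(A)$. Ram [18] has given an explicit formula, but a short argument is enough here.

The number $N_\kappa(A)$ counts the flags with dimensions $\kappa$ that satisfy $W_{j+1}=W_j+AW_j$. This is a $GL_m$-invariant condition on the pair of flags $(W,AW)$. So $N_\kappa(A)$ is the trace of $A$ composed with an equivariant operator on the permutation module of such flags. It is thus a linear combination of the irreducible characters in that module. By Steinberg [19], these are linear combinations of the permutation characters on partial flags, which are the coefficients of $\mathrm{Fl}(A)$.

Q.E.D.

## 5. Proving the general case

We begin by deducing the first generalization from the second.

**Proof of the first generalization of the product theorem**

Let $f$ have type $(a,b)$. Then $R$ has rank $a$ over $O$. On any branch of $f$, the valuations of $X$ and $Y$ have ratio $s:t$, since otherwise $f$ would have a single term of least valuation. Moreover $\zeta$ is a root of $\sum c_lz^l$, so it has degree $d$.

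By Lemma 4.1 the branch has degree at least $sd=a$. So $f$ is irreducible, $m=d$, and $R'$ has degree $1$. Theorem 4.2 gives

$$Z_N(R)=q^{d(s+t)\binom N2}\,\varepsilon\varphi_{s,t}\psi_d\big(E_N(u^d)\big),$$

and this equals $C_N(u)$ by Lemma 3.2.

Q.E.D.

To prove the second generalization we must identify $\Psi_m$. We do so with a matrix integral. Valuations are now normalized so that $X$ has valuation $1$, and $M_n(O)$ has volume $1$, so that $GL_n(O)$ has volume $(u;u)_n$. For an open set $\Omega$ of monic polynomials of degree $n$ over $O$, put

$$\mu(\Omega)=\frac1{(u;u)_n}\int\mathrm{Fl}(Y\bmod X)\,dY,$$

where the integral is over the $Y\in M_n(O)$ whose characteristic polynomial lies in $\Omega$.

**Lemma 5.1** Suppose that each element of $\Omega_1\Omega_2$ is a product $P_1P_2$ with $P_i\in\Omega_i$ in only one way, and that $\mathrm{Res}(P_1,P_2)$ always has the same finite valuation $e$. Then $\mu(\Omega_1\Omega_2)=u^e\mu(\Omega_1)\mu(\Omega_2)$.

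**Proof of Lemma 5.1**

Let $n_1,n_2$ be the two degrees. Each $Y$ in the integral has a unique stable subspace on which its characteristic polynomial lies in $\Omega_1$. This subspace reduces modulo $X$ to one of

$$\frac{q^{n_1n_2}(u;u)_n}{(u;u)_{n_1}(u;u)_{n_2}}$$

subspaces of $k^n$, and these all contribute equally. The matrices for which it reduces to the standard subspace can be written uniquely as

$$Y=\begin{pmatrix}1&0\\\xi&1\end{pmatrix}\begin{pmatrix}Y_1&B\\0&Y_2\end{pmatrix}\begin{pmatrix}1&0\\-\xi&1\end{pmatrix}.$$

Here all blocks are integral, $\xi\equiv0\pmod X$, and the characteristic polynomial of $Y_i$ lies in $\Omega_i$.

The Jacobian of this parametrization is the determinant of $\xi\mapsto\xi Y_1-Y_2\xi$, which has absolute value $u^e$. The variable $\xi$ ranges over a set of volume $u^{n_1n_2}$. Integrating over $B$ with Theorem 3.1(*i*) gives the result.

Q.E.D.

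The next lemma evaluates a zeta function studied by Denert [5]. Its relation to the major index is due to Foata and Zeilberger [6] and to Han [8]. We include a direct proof.

**Lemma 5.2** Let $\Omega$ consist of the polynomials of degree $n$ whose constant term has valuation $v$. Then $\mu(\Omega)=\sum_wu^{\mathrm{inv}(w)}h_w$, where the sum is over the words with $n$ letters U and $v$ letters D that begin with U.

**Proof of Lemma 5.2**

Fix $\alpha$, and give the color $c$ to $\alpha_c$ of the rows and $\alpha_c$ of the columns. Take a random matrix with independent entries. An entry is uniform in $XO$ if its row color is less than its column color, and it is uniform in $O$ otherwise. The coefficient of $x^\alpha$ in $\mu(\Omega)$ is the probability that the determinant has valuation $v$, divided by $\prod_c(u;u)_{\alpha_c}$.

We reveal one column at a time. Its *pivot* is an entry of least valuation and, among those, of least row color. We clear the column by row operations and delete the row and column of the pivot. These operations preserve the set in which each other column is uniform, so the remaining matrix is random in the same sense.

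Let the $i$th pivot have valuation $v_i$ and row color $c_i$, and put $c_0=1$. Let $B_i$ be the multiset of row colors remaining before step $i$. At step $i$ we reveal a column of color $\max(c_{i-1},\min B_i)$.

Such a column exists. Indeed, by induction the remaining column colors are $B_i\cup\{c_{i-1}\}$ with one least element removed. After the step they are $B_i=B_{i+1}\cup\{c_i\}$ with one least element removed.

Let $g_i(c)$ be the number of elements of $B_i$ less than $c$. The outcome $(v_i,c_i)$ requires $v_i\ge1$ if $c_i<c_{i-1}$. Counting the power series coefficients that must vanish, we find that it has probability

$$u^{(n-i+1)v_i+g_i(c_i)-g_i(c_{i-1})}\,(1-u^{r}),$$

where $r$ is the multiplicity of $c_i$ in $B_i$.

Since $g_i(c_{i-1})=g_{i-1}(c_{i-1})$ and $g_1(c_0)=g_n(c_n)=0$, the terms $g_i$ cancel in the product over $i$. The factors $1-u^r$ multiply to $\prod_c(u;u)_{\alpha_c}$.

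Now fix $v_1,\dots,v_n$ with sum $v$, and let $w=\mathrm{UD}^{v_n}\cdots\mathrm{UD}^{v_1}$. Then $\sum(n-i+1)v_i=\mathrm{inv}(w)$. The sum of $x_{c_1}\cdots x_{c_n}$ over the permitted colors is $h_w$.

Q.E.D.

Call a polynomial *pure* if all of its roots have the same finite valuation, which we call its *slope*. The next proof is a recursion of Harder–Narasimhan type.

**Lemma 5.3** The set $\Omega$ of pure polynomials of degree $sm$ and slope $t/s$ satisfies $\mu(\Omega)=u^{stm^2-\tau(m)}\varphi_{s,t}(h_m)$.

**Proof of Lemma 5.3**

Let $\mu(n,v)$ be the quantity in Lemma 5.2, and let $\mu^*(n,v)$ be the part of it that comes from pure polynomials. A polynomial with non-zero constant term factors uniquely into pure polynomials of distinct slopes. So Lemma 5.1 gives

$$\mu(n,v)=\sum u^{\sum_{i<j}n_iv_j}\prod_i\mu^*(n_i,v_i),\tag{4}$$

where the sum is over the decompositions $(n,v)=\sum(n_i,v_i)$ with $v_1/n_1>v_2/n_2>\cdots$. These equations determine $\mu^*$ by induction on $n$.

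Draw a word that begins with U as a lattice path, with U going east and D going north. Cut the path at the vertices of its upper convex hull. This writes the word uniquely as a product of words of strictly decreasing slopes, each lying weakly below its chord.

Every factor but the last ends in D, so $h_w$ is multiplicative along this product. The pairs counted by inv that straddle two factors number $\sum_{i<j}n_iv_j$. By Lemma 5.2, the sums of $u^{\mathrm{inv}(w)}h_w$ over the words lying weakly below their chords therefore solve (4). Hence they equal $\mu^*$.

For $(n,v)=(sm,tm)$ these words are the Dyck words of size $m$, and (1) finishes the proof.

Q.E.D.

We now compute the same integral in a second way. Let $G\in k[z]$ be monic of degree $m$ with $G(0)\ne0$. Let $\Omega_G$ consist of the pure polynomials of degree $sm$ and slope $t/s$ such that, as $y$ runs over the roots, the residues of $y^sX^{-t}$ run over the roots of $G^s$.

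**Lemma 5.4** The sets $\Omega_G$ partition the set $\Omega$ of Lemma 5.3, and

$$\mu(\Omega_G)=\frac{u^{stm^2}}{|GL_m(k)|}\sum_{A}\nu(A),$$

where the sum is over the $A\in GL_m(k)$ with characteristic polynomial $G$.

**Proof of Lemma 5.4**

Let $Y$ have characteristic polynomial in $\Omega$, and let $M$ be a $Y$-stable lattice. The commuting operators $\pi,T,T^{-1}$ have integral eigenvalues, so $L_0=O[\pi,T^{\pm1}]M$ is a lattice. By (2), the lattices $L_i=\pi^iL_0$ form a frame to which $Y$ is adapted and in which $M$ is generating. By Nakayama's lemma it is the only such frame.

Conversely, an adapted $Y$ has characteristic polynomial in $\Omega_G$, where $G$ is the characteristic polynomial of $\bar T$. Applying these two facts to companion matrices gives the first claim.

For a lattice $M$ and a frame $L$, let $I(M,L)$ be the integral of $\mathrm{Fl}(Y\text{ on }M/XM)$ over the adapted $Y$ with characteristic polynomial in $\Omega_G$ for which $M$ is stable and generating. The function $I$ is invariant under $GL_{sm}(F)$.

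Sum $I(M,L)/\mathrm{vol}(\mathrm{Stab}\,M\cap\mathrm{Stab}\,L)$ over the orbits of pairs. If we fix $M=O^{sm}$, the sum is $\mu(\Omega_G)$. If we fix $L$, it is

$$\frac1{\mathrm{vol}(\mathrm{Stab}\,L)}\int\nu(\bar T)\,dY,$$

taken over the adapted $Y$ for which $\bar T$ has characteristic polynomial $G$.

The adapted operators form a coset of $\mathrm{Stab}\,L$, and their determinants have valuation $tm$. So they fill a set of volume $u^{tm\cdot sm}\,\mathrm{vol}(\mathrm{Stab}\,L)$.

For a random adapted $Y$, the isomorphisms $E_i\to E_{i+t}$, with $i$ taken modulo $s$, are independent and uniform. Their composite, which is $\bar T$, is therefore uniform in $GL_m(k)$.

Q.E.D.

**Lemma 5.5** For every $A\in GL_m(k)$, we have $\nu(A)=q^{\tau(m)}\varphi_{s,t}(\mathrm{Fl}(A))$.

**Proof of Lemma 5.5**

Let $\Phi$ be the linear map that equals $q^{-\tau(j)}\Psi_j$ in degree $j$. Summing Lemma 5.4 over $G$ and comparing with Lemma 5.3, we see that the average of $\nu$ over $GL_j(k)$ is $q^{\tau(j)}\varphi_{s,t}(h_j)$. By Theorem 3.1(*iii*), this says that $\Phi(h_j)=\varphi_{s,t}(h_j)$ for all $j$.

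Let $G_1,G_2$ be relatively prime, of degrees $m_1,m_2$. Sorting irreducible factors shows that $\Omega_{G_1G_2}=\Omega_{G_1}\Omega_{G_2}$, with unique factorization. Roots $y_1,y_2$ of the two factors have $y_1/y_2\not\equiv1$, so $y_1-y_2$ has valuation $t/s$. The resultant therefore has valuation $stm_1m_2$.

Suppose also that $G_1G_2$ is squarefree. Then each of $G_1$, $G_2$ and $G_1G_2$ belongs to a single conjugacy class, and the orders of the centralizers multiply. Lemmas 5.1 and 5.4 give

$$\nu(A_1\oplus A_2)=q^{stm_1m_2}\,\nu(A_1)\,\nu(A_2).$$

We also have $\tau(m_1+m_2)=\tau(m_1)+\tau(m_2)+stm_1m_2$.

Assume first that $q$ is large in terms of $m$. Then every partition $\lambda$ of size at most $m$ is the list of degrees of the irreducible factors of some squarefree $G$ with $G(0)\ne0$. By Theorem 3.1(*ii*), $\Phi(p_\lambda)=\prod_i\Phi(p_{\lambda_i})$. So $\Phi$ is multiplicative in degrees up to $m$. Since it agrees with $\varphi_{s,t}$ on the $h_j$, it equals $\varphi_{s,t}$ in these degrees. This proves the lemma for large $q$.

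Now let $q$ be arbitrary, and regard $A$ as a matrix over the field with $q^r$ elements. By Lemma 4.3, each coefficient on either side of the lemma is an integer combination of powers of $q^r$ times point counts of fixed $k$-varieties. Zeta functions of varieties are rational, by Dwork's theorem. So the difference of the two sides has the form $\sum_jn_j\gamma_j^r$ with distinct non-zero $\gamma_j$.

This difference vanishes for all large $r$. Hence every $n_j$ is zero, and it vanishes for $r=1$.

Q.E.D.

**Proof of the second generalization of the product theorem**

Let $\tilde u$ be the reciprocal of the size of the residue field of $\tilde R$. Put

$$\Theta_N(R)=\frac{q^{-\delta N^2}}{(\tilde u;\tilde u)_N}\sum_{M\text{ normal}}\mathrm{Fl}(Y\text{ on }M/XM).$$

By Proposition 2.4, $\varepsilon(\Theta_N(R))=Z_N(R)$. We show that $\Theta_N=\mathcal Z_N$, by induction on the number of steps in Lemma 4.1.

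First case: $n=1$.

The only normal lattice is $O^N$, and $Y$ acts on $O^N/XO^N$ as zero. Theorem 3.1(*iv*) gives $\Theta_N(R)=q^{\binom N2}E_N(u)$.

Second case: $n>1$.

An $R$-lattice $M$ is normal exactly when $L=R'M$ is normal. Fix a normal $R'$-lattice $L$. The lattices $\pi^iL$ form a frame with quotients of dimension $Nm$, and $Y$ is adapted to it. By Nakayama's lemma, the $R$-lattices with $R'M=L$ are exactly the $Y$-stable generating lattices of this frame.

The $T$-stable $k$-subspaces of $L/\pi L$ are its $R'$-submodules, and these are its $Y'$-stable $k'$-subspaces. Hence

$$\mathrm{Fl}(\bar T)=\psi_d\,\mathrm{Fl}(Y'\text{ on }L/X'L),$$

where the flag function on the right is formed over $k'$.

We apply Lemma 5.5 and sum over $L$. Since $\dim_kR'/R=\tau(m)$, we obtain

$$\Theta_N(R)=q^{\tau(Nm)-N^2\tau(m)}\,\varphi_{s,t}\,\psi_d\big(\Theta_N(R')\big).$$

Finally, $\tau(Nm)-N^2\tau(m)=m(s+t-1)\binom N2$. So this is the recursion that defines $\mathcal Z_N$.

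Q.E.D.

## 6. Further Investigations

The number $Z_\infty$ is the local factor that governs how many matrix points a whole curve has.

Let $C$ be a geometrically irreducible affine plane curve over $k$, with squarefree equation $f=0$ and zeta function $\zeta_C(z)$. Let $c=\lim_{z\to1/q}(1-qz)\zeta_C(z)$. For a closed point $p$, put $u_p=q^{-\deg p}$, and let $Z_\infty(p)$ be the sum attached to the completed local ring at $p$.

**Corollary 6.1** Suppose that each singular point of $C$ satisfies the hypothesis of the product theorem over its residue field. Then

$$\lim_{n\to\infty}\frac{\#\{A,B\in M_n(k):AB=BA,\ f(A,B)=0\}}{|GL_n(k)|}=c\,\prod_{j\ge2}\zeta_C(q^{-j})\prod_{p\text{ singular}}(u_p;u_p)_\infty\,Z_\infty(p),$$

and each $Z_\infty(p)$ is the product given by Theorem 2.2.

**Proof of Corollary 6.1**

The ratio on the left is the coefficient of $z^n$ in $\sum_Qz^{\dim Q}/|\mathrm{Aut}\,Q|$, where $Q$ runs over the finite modules on $C$. This series is a product over closed points. By Hall's formula for modules over a discrete valuation ring, a smooth point contributes $\prod_{j\ge1}(1-(zu^j)^{\deg p})^{-1}$.

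So the series is $\prod_{j\ge1}\zeta_C(zu^j)$ times one correction factor for each singular point. In the disc $|z|\le1$, the first product has only a simple pole at $z=1$. Its coefficients therefore tend to $c\prod_{j\ge2}\zeta_C(u^j)$.

By the product theorem, each correction factor has absolutely summable coefficients, with sum $(u_p;u_p)_\infty Z_\infty(p)$. Dominated convergence gives the limit.

Q.E.D.

Three questions remain open.

First, for a branch that needs several steps of Lemma 4.1, Theorem 4.2 gives every $Z_N$, but we have no closed form for the limit. We do not know which of these limits are products.

Second, for relatively prime $a,b$ the sum $Z_\infty$ can be rewritten as a multiple $q$-series with visibly positive terms [11]. For other pairs our identity has a count of matrices on one side, and we have not converted that count into such a series.

Third, the products in Theorem 2.2 belong to the profile of the walk of area zero. It would be interesting to find weighted counts of matrices that give the other profiles.

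**Glossary of Mathematical terms and symbols**

$C_N$ – The generating function for chains of $N$ closed beta-sets. See section 2.

$Z_N$ – The sum of $|R^N/M|^{-N}$ over submodules of finite index. See section 2.

$\mathrm{Fl}$ – The symmetric function counting stable flags. See section 3.

$\varphi_{s,t},\ \psi_d,\ \varepsilon$ – Homomorphisms on symmetric functions. See section 3.

$\nu$ – The weighted count of generating lattices in a frame. See section 4.

$\mu$ – The integral of $\mathrm{Fl}$ over matrices with prescribed characteristic polynomials. See section 5.

**References**

[1] J. Anderson, Partitions which are simultaneously $t_1$- and $t_2$-core, *Discrete Math.* 248 (2002).

[2] A. Borodin, Periodic Schur process and cylindric partitions, *Duke Math. J.* 140 (2007).

[3] P. Brunovský, A classification of linear controllable systems, *Kybernetika* 6 (1970).

[4] S. Chern and Y. Huang, Multiple Rogers–Ramanujan type identities for inert quadratic orders, preprint.

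[5] M. Denert, The genus zeta function of hereditary orders in central simple algebras over global fields, *Math. Comp.* 54 (1990).

[6] D. Foata and D. Zeilberger, Denert's permutation statistic is indeed Euler–Mahonian, *Stud. Appl. Math.* 83 (1990).

[7] M. Goresky, R. Kottwitz and R. MacPherson, Purity of equivalued affine Springer fibers, *Represent. Theory* 10 (2006).

[8] G.-N. Han, Une transformation fondamentale sur les réarrangements de mots, *Adv. Math.* 105 (1994).

[9] Y. Huang, Mutually annihilating matrices, and a Cohen–Lenstra series for the nodal singularity, *J. Algebra* 619 (2023).

[10] Y. Huang and R. Jiang, Motivic Coh and Quot zeta functions of singular curves, preprint.

[11] Y. Huang, R. Jiang and A. Oblomkov, Quot scheme of points on torus knot singularities, arXiv:2608.16086.

[12] Y. Huang, K. Lau and K. Ono, Rogers–Ramanujan identities from the geometry of $X^a=Y^b$, arXiv:2609.20567.

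[13] R. E. Kalman, Kronecker invariants and feedback, in *Ordinary Differential Equations*, Academic Press, 1972.

[14] O. Kivinen and C.-C. Tsai, Shalika germs for tamely ramified elements in $GL_n$, arXiv:2209.02509.

[15] I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, second edition, Oxford, 1995.

[16] J. B. Olsson and D. Stanton, Block inclusions and cores of partitions, *Aequationes Math.* 74 (2007).

[17] J. Piontkowski, Topology of the compactified Jacobians of singular curves, *Math. Z.* 255 (2007).

[18] S. Ram, Subspace profiles over finite fields and $q$-Whittaker expansions of symmetric functions, arXiv:2309.16607.

[19] R. Steinberg, A geometric approach to the representations of the full linear group over a Galois field, *Trans. Amer. Math. Soc.* 71 (1951).

[20] J. Vandehey, *A General Theory of $(s,t)$-Core Partitions*, thesis, University of Oregon, 2008, arXiv:0809.2134.

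[21] J.-L. Waldspurger, Sur les germes de Shalika pour les groupes linéaires, *Math. Ann.* 284 (1989).

[22] Z. Yun, Orbital integrals and Dedekind zeta functions, in *The Legacy of Srinivasa Ramanujan*, Ramanujan Math. Soc., 2013.
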